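# A logarithmic strong approximation of Galton–Watson genealogies by Brownian trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a critical Galton–Watson tree whose reproduction law has an exponential moment, conditioned to have $n$ individuals. We couple it with a Brownian continuum random tree of mass $n$ so that their Gromov–Hausdorff distance, before any rescaling, is $O(\log n)$ with exponential tails. This is a Komlós–Major–Tusnády theorem for trees. The order $\log n$ is optimal, except possibly when the second and third moments satisfy one algebraic relation. The proof combines the ballot theorem with a recursive quantile coupling. Applications to allelic trees and allelic clusters are included.

## 1. Introduction

We consider a critical Galton–Watson population issued from one ancestor and conditioned to have $n$ members. Its genealogical tree is a metric space with diameter of order $\sqrt n$. Aldous [1] proved that, when the variance is finite, this space converges in law after rescaling to the Brownian continuum random tree. We refer to [10, 11, 13] for other proofs and extensions.

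This approximation underlies the asymptotic theory of populations with neutral mutations. Bertoin [4] used the ballot theorem to compute the law of the partition of such a population into clusters sharing an allele. He related its limit to the fragmentation of the Brownian tree introduced by Aldous and Pitman [3]; see [5, 7, 8] for later developments. These limit theorems concern the largest scale, whereas a population contains families of all sizes. One would like to know down to which scale a single Brownian tree can reproduce the whole genealogy.

For random walks, the corresponding question was settled by Komlós, Major and Tusnády [12]: under an exponential moment, the error is $O(\log n)$. A version for bridges can be found in [9]. This applies directly to trees with geometric reproduction law, whose contour is a simple random walk. For a general law, the random walk which encodes the tree determines the distances only approximately. Marckert and Mokkadem [15] bounded the discrepancy by $n^{1/4+\varepsilon}$, and the resulting error is the best general one that we know of. The exponent $1/4$ is inherent in that method, since the discrepancy is essentially a sum of about $\sqrt n$ centered terms.

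The purpose of this work is to show that the true order of the error is logarithmic. For every critical reproduction law with an exponential moment, we couple the conditioned tree with a Brownian tree so that all distances agree up to $O(\log n)$. The sizes of all the subtrees are matched as well (Theorem 1). We also prove that no coupling does better, unless the variance $\sigma^2$ and the third factorial moment $\mu_3$ satisfy $2\mu_3=3\sigma^4$ (Theorem 2). Thus the exact rate in Aldous' theorem is $n^{-1/2}\log n$ for uniform labeled trees and for binary trees, for instance. In the model of [4], the logarithmic approximation holds for the tree of alleles, and simultaneously for all the allelic clusters (Corollary 1).

Our approach does not encode the tree by a path. We climb one generation toward a uniformly chosen individual and record only the mass which is left aside. The number of children is kept hidden at this stage, and this is what removes the fluctuations of order $n^{1/4}$. The recorded mass is coupled with its Brownian counterpart by the quantile transform, the mismatch is absorbed by Brownian scaling, and the operation is repeated in each part. Iterated quantile coupling goes back to [12] (see also [16]), and recursive decompositions of random trees have been used by Aldous [2] and by Haas and Miermont [11]. The difficulty here is that a line of descent goes through about $\sqrt n$ steps, whose errors must add up to only $O(\log n)$.

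## 2. Galton–Watson forests and Brownian forests

We first describe two parallel ways of splitting a forest, one discrete and one continuous.

### 2.1. Basic setting

Let $\xi$ be a nonnegative integer-valued variable with law $(p_\nu)$, such that

$$
\mathbb E(\xi)=1,\qquad \sigma^2:=\operatorname{Var}(\xi)>0,\qquad \mathbb E(e^{\alpha\xi})<\infty\ \text{ for some }\alpha>0. \tag{1}
$$

Let $h$ be the greatest common divisor of its support. The positive constants $c,C$, and those implicit in $O(\cdot)$ and $\lesssim$, depend only on the law of $\xi$. Sizes are always assumed to have positive probability.

We write $\mathbb T$ for the Galton–Watson tree and $\mathbb T_n$ for this tree conditioned to have $n$ vertices. The subtree formed by a vertex $u$ and its descendants is denoted by $\mathbb T(u)$. Let $\mathbb F(j,m)$ be a forest of $j$ independent copies of $\mathbb T$ conditioned to have $m$ vertices in total.

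In a forest, $b(u,v)$ denotes the generation of the last common ancestor of $u$ and $v$. The roots are at generation $0$, and $b(u,v)=0$ when there is no common ancestor. In a tree, the graph distance is

$$
d(u,v)=b(u,u)+b(v,v)-2b(u,v). \tag{2}
$$

Let $S$ be a random walk with steps distributed as $\xi-1$. By the ballot theorem (Chapter 6 in [19]), the probability that $k\ge1$ trees have $x$ vertices in total is

$$
f_k(x)=\frac kx\,\mathbb P(S_x=-k).
$$

It vanishes unless $x\equiv k \pmod h$. We set $f_0(x)=\mathbf 1_{\{x=0\}}$.

We shall use the local limit theorem in the Cramér range (see, e.g., [6]). There are $\varepsilon_0>0$ and a function $I(s)=s^2/(2\sigma^2)+O(s^3)$, analytic near $0$, such that for $1\le k\le\varepsilon_0x$ and $x\equiv k\pmod h$,

$$
\mathbb P(S_x=-k)=\frac h{\sqrt{2\pi\sigma^2x}}\exp\bigl(-xI(k/x)+O(k/x)\bigr). \tag{3}
$$

To see the form of the error term, tilt the steps so that their mean is $-k/x$. Their variance becomes $\sigma^2+O(k/x)$. At the mean, the local limit theorem has relative error $O(1/x)$, uniformly over small tilts, because the first Edgeworth term vanishes there.

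Together with the bound $\mathbb P(S_x=-k)\lesssim x^{-1/2}$, this gives, for all $k,x\ge1$ with $x\equiv k\pmod h$,

$$
\mathbb P(S_x=-k)=\frac h{\sqrt{2\pi\sigma^2x}}\bigl(1+O(k^2/x)\bigr). \tag{4}
$$

In particular, $\mathbb P(|\mathbb T|=n)$ is of order $n^{-3/2}$ and $\mathbb P(|\mathbb T|\ge x)$ is of order $x^{-1/2}$.

Finally, let $W$ be the sum of $k$ independent copies of a variable $X\ge1$ with $\mathbb P(X\ge x)\gtrsim x^{-1/2}$ for $x\ge1$. Then

$$
\mathbb P(W\le k^2/s)\le e^{-cs},\qquad s>0. \tag{5}
$$

Indeed, $\mathbb E(e^{-\lambda X})\le e^{-c_0\sqrt\lambda}$ for $\lambda\le1$ and some $c_0\in(0,1]$. For $s\le k$, apply Markov's inequality with $\sqrt\lambda=c_0s/(2k)$. For $s>k$, the event is empty.

### 2.2. Splitting a Galton–Watson forest

Mark a uniform vertex of $\mathbb F(j,m)$. We split the forest into a *principal part* and a *lateral part*, and define a parameter $K$, as follows.

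- If $j\ge2$, the principal part is the tree containing the mark, and the lateral part consists of the other trees. We call this a *forest step* and set $K=j-1$.
- If $j=1$, we delete the root and write $\nu$ for its number of children. The principal part is the remaining tree which contains the mark; it is empty if the mark is the root. The lateral part consists of the other remaining trees. We call this a *root step* and set $K=\sigma^2$.

Let $Y$ be the size of the principal part.

**Lemma 1.** *Given $Y$, and also $\nu$ in a root step, the two parts are independent Galton–Watson forests conditioned on their sizes. For $y\ge1$ and $x=m-y$, we have in a forest step*

$$
\mathbb P(Y=y)=\frac{\mathbb P(S_y=-1)}{\mathbb P(S_m=-K-1)}\,f_K(x).
$$

*In a root step, $\mathbb P(Y=0)=1/m$ and*

$$
\mathbb P(Y=y)=\frac{\mathbb P(S_y=-1)}{\mathbb P(S_m=-1)}\sum_{\nu\ge1}\nu p_\nu f_{\nu-1}(x-1).
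$$

*Proof.* The weight of a marked forest is the product of the weights of its parts, times $p_\nu$ in a root step. The marked trees of size $y$ have total weight $yf_1(y)=\mathbb P(S_y=-1)$. The principal part can occupy $j$ positions in a forest step and $\nu$ positions in a root step. It remains to divide by $mf_j(m)=j\,\mathbb P(S_m=-j)$. ∎

### 2.3. Splitting a Brownian forest

For $\kappa\ge0$ and $m>0$, let $R$ be a three-dimensional Bessel bridge from $\kappa/\sigma$ to $0$ with duration $m$. For $\kappa>0$, this is a Brownian motion conditioned to first hit $0$ at time $m$. For $\kappa=0$, it is a Brownian excursion. Set

$$
H_s=\frac2\sigma\Bigl(R_s-\min_{[0,s]}R\Bigr),\qquad b^*(s,s')=\min_{[s\wedge s',\,s\vee s']}H .
$$

The interval $[0,m]$, equipped with Lebesgue measure and the kernel $b^*$, is the *Brownian forest* $\mathbb B(\kappa,m)$ with *floor* $\kappa$ and *mass* $m$. Multiplying the kernel by $\rho$ and the measure by $\rho^2$ turns it into $\mathbb B(\rho\kappa,\rho^2m)$.

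For $\kappa=0$, formula (2) applied to $b^*$ defines a pseudo-distance $d^*$. The quotient space $\mathcal T_m$ is the Brownian tree of mass $m$, normalized so that $n^{-1/2}\mathbb T_n$ converges in law to $\mathcal T_1$.

**Lemma 2.** *The forests $\mathbb B(\kappa,m)$ and $\mathbb B(\kappa',m)$ can be coupled so that their kernels differ by at most $4|\kappa-\kappa'|/\sigma^2$. Moreover, for $t\ge1$,*

$$
\mathbb P\bigl(\max H>C(\kappa+\sqrt{mt})\bigr)\le Ce^{-t}.
$$

*Proof.* Let $w$ be a Brownian bridge in $\mathbb R^3$ from $0$ to $0$ with duration $m$, and let $e_1$ be a unit vector. For every $\kappa$ we may take $R_s=|w_s+(1-s/m)\kappa e_1/\sigma|$. Both claims follow from the triangle inequality and the Gaussian tail of $\max|w|$. ∎

Now mark a uniform time $U$ in $\mathbb B(j-1,m)$.

- If $j\ge2$, the principal part is the excursion of $H$ straddling $U$. The lateral part is the concatenation of the other excursions.
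- If $j=1$, set $\tau=H_U\wedge1$. The principal part is the excursion of $H$ above level $1$ straddling $U$; it is empty if $H_U\le1$. The lateral part is the concatenation of the excursions grafted on the ancestral line of $U$ below level $\tau$, in the order of their grafting heights.

The two parts cover $[0,m]$ up to a null set. Let $Y^*$ be the mass of the principal part. With $K$ as before and $x=m-y$, define

$$
z(y)=\frac K\sigma\sqrt{\frac1x-\frac1m},\qquad
q(y)=\frac{K\sqrt m}{\sqrt{2\pi\sigma^2\,y\,x^3}}\;e^{-z(y)^2/2}.
$$

Observe that $q(y)\,dy=\sqrt{2/\pi}\,e^{-z^2/2}\,dz$. This Gaussian change of variables appears in [3].

**Lemma 3.** (i) *In a forest step, $Y^*$ has density $q$. Given $Y^*$, the parts are independent and distributed as $\mathbb B(0,Y^*)$ and $\mathbb B(K,m-Y^*)$.*

(ii) *In a root step, $Y^*$ has density $e^{-\sigma^2/(2m)}q$ on $(0,m)$, and the rest of its law is an atom at $0$. Given $(Y^*,\tau)$, the parts are independent and distributed as $\mathbb B(0,Y^*)$ and $\mathbb B(\sigma^2\tau,m-Y^*)$.*

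*Proof.* Before conditioning, the excursions on a floor $\kappa$ form a Poisson process. Their durations have intensity $\kappa(2\pi\sigma^2y^3)^{-1/2}dy$, and their total duration has density

$$
f^*_\kappa(x)=\kappa(2\pi\sigma^2x^3)^{-1/2}e^{-\kappa^2/(2\sigma^2x)}.
$$

The Palm formula (see [18]) gives (i), the density of $Y^*$ being $K(2\pi\sigma^2y)^{-1/2}f_K^*(x)/(mf_K^*(m))=q(y)$.

For (ii) we use Bismut's decomposition (Chapter XII in [20]). Under the Itô measure with a marked time, the height of the mark is distributed as a multiple of Lebesgue measure. Given this height, the excursions grafted on the ancestral line form a Poisson process. In our normalization, one unit of height corresponds to a floor $\sigma^2$.

We cut the line at height $1$ and condition on the total mass. This yields the stated conditional laws. Since $\int_0^\infty f^*_{\sigma^2a}(y)\,da=(2\pi\sigma^2y)^{-1/2}$, the density of $Y^*$ is $f^*_{\sigma^2}(x)\sqrt{m/y}=e^{-\sigma^2/(2m)}q(y)$. ∎

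The kernels behave in the same way in the discrete and Brownian settings. In a forest step, the kernel of the whole equals that of each part on that part, and vanishes between the parts. In a root step, it exceeds the kernel of the principal part by exactly $1$ and that of the lateral part by an amount in $[0,1]$. Between the parts it lies in $[0,1]$.

### 2.4. Two functionals of ancestral lines

Split $\mathbb T_n$, then split each nonempty part with a fresh mark, and continue until nothing is left. There are at most $2n$ steps. The forests encountered are called *pieces*. Every subtree $\mathbb T(u)$ is a piece, and $u$ is deleted when that piece is split.

Let $v=v_0,v_1,\dots,v_\ell$ be the ancestral line of a vertex $v$, ending at the root. Let $\nu_i$ be the number of children of $v_i$, and let $J_i$ be the event that the mark used to split $\mathbb T(v_i)$ falls outside $\mathbb T(v_{i-1})$.The errors in our coupling will be controlled by

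$$
Q(v)=\sum_{i=1}^{\ell}\frac{i}{|\mathbb T(v_i)|},\qquad
D(v)=\sum_{i=1}^{\ell}\nu_i\mathbf 1_{J_i}.
$$

**Lemma 4.** *For all $t>0$,*

$$
\mathbb P\Bigl(\max_{v\in\mathbb T_n}\bigl(Q(v)+D(v)\bigr)>t\Bigr)\le Cn^Ce^{-ct}.
$$

*Proof.* We remove the conditioning, at the cost of a factor $Cn^{3/2}$. By the many-to-one formula (see [14]), the expected sum over the vertices of generation $\ell$ is an expectation for the following model. The $\nu_i$ are independent with law $(\nu p_\nu)$. The sizes $N_i=|\mathbb T(v_i)|$ satisfy $N_i=N_{i-1}+X_i$, where $X_i$ is one plus the sum of $\nu_i-1$ independent copies of $|\mathbb T|$. The pairs $(\nu_i,X_i)$ are i.i.d. and independent of $N_0$. Given the tree, the events $J_i$ are independent with probabilities $X_i/N_i$.

Since $\ell<n$, it suffices to find $a>0$ such that, in this model,

$$
\mathbb E(e^{aQ})\le Cn^C\qquad\text{and}\qquad \mathbb E(e^{aD};N_\ell=n)\le n .
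$$

For $r\ge0$, let $W_r$ be the sum of the $X_i$ with $2^r<i\le2^{r+1}$. The terms of $Q$ with $2^{r+1}\le i<2^{r+2}$ add up to at most $8\cdot4^r/W_r$. By (5), these variables have uniformly exponential tails. They are independent, and at most $\log_2n$ of them are needed. This proves the first bound.

Next, the function $x\mapsto x/(N+x)$ is increasing and subadditive. The tail estimate for $|\mathbb T|$ therefore gives, for all $N\ge1$,

$$
\mathbb E\Bigl(\frac{X_1}{N+X_1}\Bigm|\nu_1\Bigr)\le\frac{C\nu_1}{\sqrt N},\qquad
\mathbb E\Bigl(\frac{X_1}{N+X_1}\Bigr)\ge\frac c{\sqrt N}.
$$

Consequently, given the variables with indices less than $i$, the conditional expectation of $e^{a\nu_i\mathbf 1_{J_i}}N_{i-1}/N_i$ is at most

$$
1-\frac{c-C\,\mathbb E\bigl(\nu_1(e^{a\nu_1}-1)\bigr)}{\sqrt{N_{i-1}}}.
$$

By (1), this is at most $1$ when $a$ is small. Hence $\mathbb E(e^{aD}N_0/N_\ell)\le1$, which proves the second bound. ∎

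## 3. Some applications of quantile coupling

### 3.1. Coupling one step

The following estimate is deterministic and holds over the whole range of $Y$.

**Lemma 5.** *There are constants $C_*$ and $C$ with the following property. In either kind of step, if $m\ge C_*K$, the quantile coupling of $Y$ and $Y^*$ satisfies a.s.*

$$
|Y^*-Y|\le C\Bigl(1+\frac{KY}m+\sqrt Y\Bigl(1-\frac Ym\Bigr)^{3/2}\Bigr). \tag{6}
$$

*Proof.* Call $y$ *admissible* if $y=0$ or $y\equiv1\pmod h$. Write $x=m-y$, $z=z(y)$ and

$$
\eta=\frac Kx=\frac Km+\frac{\sigma^2z^2}K .
$$

Note that $K\ge\min(1,\sigma^2)$.

*A local estimate.* We claim that, for admissible $y\ge1$ and $\eta$ smaller than some constant,

$$
\mathbb P(Y=y)=\bigl(1+O(1/y)\bigr)\,e^{O(\eta(1+z^2))}\int_y^{y+h}q(s)\,ds. \tag{7}
$$

In a forest step, insert (3) and (4) into Lemma 1. Replacing $K+1$ by $K$ in the right-hand side of (3), at time $m$, costs a factor $e^{O(K/m)}$. Put $I_0(s)=I(s)-s^2/(2\sigma^2)$. The derivative of $x\mapsto xI_0(K/x)$ is $O(K^3/x^3)$, so

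$$
xI_0(K/x)-mI_0(K/m)=O\bigl(K^3(x^{-2}-m^{-2})\bigr)=O(\eta z^2).
$$

The remaining factors multiply to $hq(y)$.

In a root step, $z$ is bounded. By (4) and the identity $\sum\nu(\nu-1)p_\nu=\sigma^2$,

$$
\sum_\nu\nu p_\nu f_{\nu-1}(x-1)=h\sigma^2(2\pi\sigma^2x^3)^{-1/2}\bigl(1+O(1/x)\bigr),
$$

which again leads to $hq(y)$. Finally, $(\log q)'=O(1/y+\eta)$ on $[y,y+h]$, and (7) follows.

*Comparison of quantiles.* Let $V$ be the uniform variable which drives the coupling. Let $Z$ be the absolute value of a standard Gaussian variable, $\Phi$ its distribution function, and $Z^*=z(Y^*)$. By Lemma 3, $\Phi(Z^*)=V$ in a forest step and $\Phi(Z^*)=V+O(1/m)$ in a root step.

We choose a large constant $C_1$, and then a much larger constant $C_2$. In this part of the proof, implicit constants may depend on $C_1$ but not on $C_2$. Suppose that $y$ is admissible, that $x\ge C_2K$, and that $\mathbb P(Y<y)\le V\le\mathbb P(Y\le y)$. We shall prove that

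$$
|(Z^*)^2-z^2|\lesssim\eta z^2+\frac{zK}m+\frac{K^2}{m^2}. \tag{8}
$$

Assume first that $z\le1$, which is always the case in a root step. Summing (7), we get

$$
|V-\Phi(z)|\lesssim\frac1m+\int_0^m\frac{q(s)}{1+s}\,ds+\eta\,\Phi(z)+\int_y^{y+h}q(s)\,ds .
$$

Since $q(s)\lesssim K/(m\sqrt s)$ for $s\le2m/3$, the first integral is $O(K/m)$. So is the second when $y\le m/2$. When $y>m/2$, the second is $O(Kx^{-3/2})=O(\eta z)$.

Thus $|\Phi(Z^*)-\Phi(z)|\lesssim K/m+\eta z\le2/C_2$. The density of $Z$ is bounded below on $[0,2]$, so $|Z^*-z|\lesssim K/m+\eta z$. This implies (8).

Assume now that $z>1$, so that we are in a forest step and $\sigma^2/K\le\eta$. Let $\eta_w=K/m+\sigma^2w^2/K$. When $z(s)\ge1$, we have $1/s\lesssim\eta_{z(s)}$. By (7), the probability $\mathbb P(y\le Y\le m-C_1K)$ thus lies between the two quantities

$$
\mathbb E\bigl(e^{\pm C_0\eta_ZZ^2};\,z<Z<z_1\bigr).
$$

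Here $C_0$ does not depend on $C_1$, and $z_1$ satisfies $1/C_1\le\eta_{z_1}\le2/C_1$. We require $C_1\ge16C_0$.

Put $G=Z^2-z^2$. On the event $\{z<Z<z_1\}$,

$$
\eta_ZZ^2\le\eta z^2+2\eta_ZG,\qquad
2C_0\eta_ZG\le\min\bigl(G/4,\;2C_0\eta\,G(1+G)\bigr).
$$

The hazard rate of $Z$ at $w$ lies between $w$ and $w+1$. In particular, $\mathbb P(G>g\mid Z>z)\le e^{-g/2}$. Also $z_1^2-z^2\gtrsim K$, and $e^{-cK}\lesssim1/K\lesssim\eta$. It follows that

$$
\mathbb P(y\le Y\le m-C_1K)=e^{O(\eta z^2)}\,\mathbb P(Z>z).
$$

For the remaining values of $Y$, Lemma 1, (3) and (5) give

$$
\mathbb P(Y>m-C_1K)\lesssim e^{CK^2/m}\sum_{x'<C_1K}f_K(x')\le e^{CK^2/m-cK/C_1}.
$$

Now $\mathbb P(Z>z)\gtrsim e^{-z^2}$, and both $z^2$ and $K^2/m$ are $O(K/C_2)$. For $C_2$ large, the last display is therefore $O(\eta)\,\mathbb P(Z>z)$.

We conclude that $\mathbb P(Y\ge y)=e^{O(\eta z^2)}\mathbb P(Z>z)$. The same argument applies at $y+h$, where $z^2$ has increased by $O(\eta^2)$. Hence $1-\Phi(Z^*)=e^{O(\eta z^2)}(1-\Phi(z))$. The lower bound on the hazard rate now gives $|(Z^*)^2-z^2|\lesssim\eta z^2$, which proves (8).

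*Return to masses.* Put $x^*=m-Y^*$. Since $z^2=K^2y/(\sigma^2xm)$, inequality (8) reads

$$
\Bigl|\frac1{x^*}-\frac1x\Bigr|\lesssim\frac{Ky}{x^2m}+\frac{\sqrt y}{\sqrt x\,m^{3/2}}+\frac1{m^2}.
$$

The right-hand side is $O\bigl(x^{-1}(\eta+m^{-1/2})\bigr)$, so $x^*\le2x$ when $C_2$ is large. Multiplying by $xx^*$ gives (6) whenever $m-Y\ge C_2K$.

Finally, take $C_*=3C_2$ and suppose that $m-Y<C_2K$. Let $y_0$ be the largest admissible value with $m-y_0\ge C_2K$. Then $V\ge\mathbb P(Y\le y_0)$, and by monotonicity $x^*\le2(m-y_0)\lesssim K$. Thus $|Y^*-Y|\lesssim K$. Since $Y\ge m/2$, (6) holds in this case too. ∎

### 3.2. The strong approximation

Let $\Pi$ be a measurable map from a subset of full measure of $\mathbb B(0,n)$ to $\mathbb T_n$. We assess it by three quantities:

$$
\Delta_1=\sup_{s,s'}\bigl|d^*(s,s')-d(\Pi s,\Pi s')\bigr|,\qquad
\Delta_2=\max_{u}d(u,\operatorname{Im}\Pi),
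$$

$$
\Delta_3=\max_u\Bigl(\sqrt{\operatorname{Leb}\bigl(\Pi^{-1}\mathbb T(u)\bigr)}-\sqrt{|\mathbb T(u)|}\Bigr)^2 .
$$

A set of full measure is dense in $\mathcal T_n$. Hence the Gromov–Hausdorff distance $d_{\rm GH}(\mathbb T_n,\mathcal T_n)$ is at most $\Delta_1/2+\Delta_2$. Here is our main result.

**Theorem 1.** *Assume (1). For every $n$, one can construct $\mathbb T_n$, $\mathbb B(0,n)$ and $\Pi$ on the same probability space so that*

$$
\mathbb P\bigl(\Delta_1+\Delta_2+\Delta_3>C\log n+t\bigr)\le Ce^{-ct},\qquad t\ge0.
$$

*In particular,*

$$
\mathbb P\bigl(d_{\rm GH}(\mathbb T_n,\mathcal T_n)>C\log n+t\bigr)\le Ce^{-ct},\qquad t\ge0 .
$$

**Remarks.** 1. The laws of $n^{-1/2}\mathbb T_n$ and $\mathcal T_1$ on the Gromov–Hausdorff space are thus within $O(n^{-1/2}\log n)$ of each other. This holds for the Prokhorov distance and for the Wasserstein distance of any fixed order.

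2. The bound on $\Delta_3$ says that, simultaneously for all individuals, a progeny of size $m\ge\log n$ is represented by a Brownian mass $m+O(\sqrt{m\log n})$.

3. The coupling does not preserve the planar order. We make no claim about the uniform distance between contour functions.

*Proof.* **Construction.** By induction on $m$, we couple $P=\mathbb F(j,m)$ with a Brownian forest $B(P)$ distributed as $\mathbb B(j-1,m)$, and we define a map $\Pi_P:B(P)\to P$ almost everywhere.

First sample $(Y,Y^*)$ by the quantile coupling. In a root step, sample also $\nu$ given $Y$ and $\tau$ given $Y^*$. This fixes the parameters of the two discrete parts and of the two Brownian parts. We treat the principal and lateral parts independently.

Let $m'$ be the size prescribed for a discrete part $P'$, and $m^*$ the mass prescribed for the corresponding Brownian part. If $m'>0$, sample $(P',B(P'),\Pi_{P'})$ by induction and rescale $B(P')$ by the factor

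$$
\rho=\sqrt{m^*/m'} .
$$

For the lateral part, use Lemma 2 to change the floor to the value prescribed by Lemma 3. If $m'=0$, which can happen only in a root step, sample the Brownian part freely.

By Lemmas 1 and 3, the parts have the correct conditional laws. We may therefore assemble them into $P$ and $B(P)$, using the conditional law of each whole given its parts. The map $\Pi_P$ is given by $\Pi_{P'}$ on each part. A Brownian part whose discrete counterpart is empty is sent to the root.

Taking $P=\mathbb T_n$ defines the coupling and the map $\Pi$. The discrete pieces which appear have the law described in Section 2.4.

Write $E_P(s,s')=|b^*(s,s')-b(\Pi_Ps,\Pi_Ps')|$, where the kernels are those of $B(P)$ and $P$. If $s$ and $s'$ lie in the Brownian part corresponding to a nonempty $P'$, then, with the obvious identification of points,

$$
E_P\le\rho E_{P'}+|\rho-1|\,b_{P'}+\gamma . \tag{9}
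$$

Here $b_{P'}$ is the kernel of $P'$ evaluated at the two images, and $\gamma=0$ for a principal part. For the lateral part in a forest step, the floor changes from $\rho(K-1)$ to $K$, so $\gamma\lesssim1+K|\rho-1|$. For the lateral part in a root step, it changes from at most $\rho\nu$ to at most $\sigma^2$, so $\gamma\lesssim1+\rho\nu$.

**A good event.** Fix $t\ge1+\sigma^2+\log n$. We work on the event where the following two conditions hold:

- $Q(v)+D(v)\le t$ for every vertex $v$;
- $\mathbb B(0,n)$ and every Brownian part produced in the construction have height at most $C(\kappa+\sqrt{m^*t})$, where $\kappa$ and $m^*$ denote their floor and mass at the step which produces them.

There are at most $4n$ such parts, and each is a Brownian forest conditionally on the preceding choices. By Lemmas 2 and 4, the event has probability at least $1-Cn^Ce^{-ct}$. It suffices to show that $\Delta_1+\Delta_2+\Delta_3\lesssim t$ on this event.

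Let $M=C_3t$, where $C_3\ge C_*$ is a large constant. Call a part *large* if its size exceeds $M$, and *small* otherwise. If $n\le M$, both trees have height $O(t)$ and the claim is obvious. So assume $n>M$.

**Chains.** A *chain* is a sequence $\mathbb T_n=P_0,P_1,\dots,P_r$ of large pieces, each of which is a part of the preceding one. Let $m_k$ be the size of $P_k$. Let $K_k$, $\rho_k$ and $\gamma_k$ refer to step $k$, which leads from $P_{k-1}$ to $P_k$, and put $\varepsilon_k=|\rho_k-1|$. Let $L_k$ be the number of root steps among the steps $k+1,\dots,r$. Finally, let $v$ be the root of one of the trees of $P_r$.

Apart from the principal root steps, the steps of the chain come in *runs*. A run begins with a lateral root step at an ancestor of $v$, whose number of children $\nu$ is counted in $D(v)$. It continues with at most $\nu-1$ forest steps, in which $K_k\le\nu$, and all of which are lateral except perhaps the last. In particular, the runs contain at most $t$ steps in total.

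For the same reason, every large piece has parameter $K\le t$, so Lemma 5 applies to it. By (6), $\varepsilon_k\lesssim t/M+M^{-1/2}$, and we choose $C_3$ so that $\varepsilon_k\le1/2$. The bounds on $\gamma$ then yield

$$
\sum_{k=1}^r\gamma_k\lesssim t+t\sum_{k=1}^r\varepsilon_k . \tag{10}
$$

The key estimate is that, for every $\lambda\in[1,m_r]$,

$$
\sum_{k=1}^r\varepsilon_k(L_k+\lambda)\lesssim t+\frac{\lambda^2}{m_r}. \tag{11}
$$

To prove it, set

$$
\ell_k=L_k+\lambda,\qquad a_k=1-\frac{m_k}{m_{k-1}},\qquad w_k=\frac1{m_k}-\frac1{m_{k-1}}=\frac{a_k}{m_k}.
$$

Note that $\ell_k\le2m_k$ and $\sum a_k\le\log n\le t$. We have $m_k=Y$ in a principal step, while $m_k$ equals $m_{k-1}-Y$ or $m_{k-1}-Y-1$ in a lateral step. Dividing (6) by $m_k$, we obtain

$$
\varepsilon_k\lesssim
\begin{cases}
1/m_k+K_k/m_{k-1}+\sqrt{a_kw_k}&\text{in a principal step},\\[2pt]
1/m_k+K_kw_k+\sqrt{w_k}&\text{in a lateral step}.
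\end{cases} \tag{12}
$$

We multiply by $\ell_k$ and sum the terms separately.

In a root step, the first two terms of (12) are $O(1/m_k)$. The integers $L_k$ are distinct for distinct root steps, and $P_k$ contains $\mathbb T(v_{L_k})$. Separating the cases $L_k\ge\lambda$ and $L_k<\lambda$, we get

$$
\Sigma:=\sum_{\text{root steps}}\frac{\ell_k}{m_k}\le2Q(v)+\frac{4\lambda^2}{m_r}.
$$

In a forest step, the first term of (12) contributes at most $2$, and there are at most $t$ such steps. Within a run, $\ell_k$ is constant and the $w_k$ telescope. The second terms of its forest steps therefore contribute at most $4\nu$, hence at most $4D(v)\le4t$ over all the runs.

By the inequality $2xy\le x^2+y^2$, the third terms contribute at most

$$
\sum_k\ell_k^2w_k+\sum_ka_k+\#\{\text{lateral steps}\}\le\sum_k\ell_k^2w_k+2t .
$$

Now $\ell_k-\ell_{k+1}$ equals $1$ if step $k+1$ is a root step, and $0$ otherwise. Summation by parts gives

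$$
\sum_{k=1}^r\ell_k^2w_k\le\frac{\lambda^2}{m_r}+\sum_{k=1}^{r-1}\frac{\ell_k^2-\ell_{k+1}^2}{m_k}\le\frac{\lambda^2}{m_r}+3\Sigma .
$$

This proves (11). Choosing $\lambda=M$, and then $\lambda=\sqrt{tm_r}$, we find

$$
\sum_k\varepsilon_k(L_k+M)\lesssim t,\qquad
\sum_k\varepsilon_k\lesssim\sqrt{t/m_r}\le1 . \tag{13}
$$

**Distances.** Consider a small part, possibly empty, of a large piece. By (6), the corresponding Brownian part has mass $O(t)$. Its floor is at most $t$, so its height is $O(t)$.

Take $s,s'$ in the domain of $\Pi$. Let $P_0,\dots,P_r$ be the maximal chain whose Brownian forests contain both points. When $P_r$ is split, the two points fall either in different parts or in the same small part. In both cases $b_{P_r}\le M+1$ and $E_{P_r}\lesssim t$. It follows that $b_{P_k}\le L_k+M+1$ for all $k\le r$.

Iterating (9), and using (10) and (13), we obtain for every $i\le r$

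$$
E_{P_i}\lesssim\exp\Bigl(\sum_k\varepsilon_k\Bigr)\Bigl(t+\sum_k\varepsilon_k(L_k+M+1)+\sum_k\gamma_k\Bigr)\lesssim t. \tag{14}
$$

By (2), the case $i=0$ gives $\Delta_1\lesssim t$.

Next, let $u$ be a vertex and $P$ the last large piece containing it. Then $u$ has generation at most $M+1$ in $P$. The points of $B(P)$ with height at most $1$ have positive measure. By (14), they are sent to vertices with generation $O(t)$ in $P$. Since the roots of $P$ are within distance $2$ of each other in $\mathbb T_n$, we conclude that $\Delta_2\lesssim t$.

**Masses.** If $\mathbb T(u)$ is large, it is the last piece $P_r$ of a chain, and its preimage has measure $m_r\prod_k\rho_k^2$. By (13),

$$
\sqrt{m_r}\,\Bigl|\prod_k\rho_k-1\Bigr|\lesssim\sqrt t .
$$

If $\mathbb T(u)$ is small, it is contained in a small part of a large piece. Its size and the measure of its preimage are then both $O(t)$. Hence $\Delta_3\lesssim t$, and the proof is complete. ∎

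### 3.3. Allelic trees and allelic clusters

We now turn to the model of [4]. A typical individual has $\xi^{(\mathrm c)}$ clone-children and $\xi^{(\mathrm m)}$ mutant-children, and each mutant carries a new allele. The individuals sharing an allele form a tree, called an *allelic cluster*. Contracting each cluster to a vertex produces the *allelic tree*.

**Corollary 1.** (i) *Suppose that $\xi^{(\mathrm c)}+\xi^{(\mathrm m)}$ satisfies (1) and that $\mathbb E(\xi^{(\mathrm m)})>0$. The two variables may be dependent. Conditionally on there being $k$ alleles, the allelic tree satisfies the conclusion of Theorem 1, with $k$ in place of $n$ and $\sigma^2/\mathbb E(\xi^{(\mathrm m)})$ in place of $\sigma^2$.*

(ii) *Suppose that $\xi^{(\mathrm c)}$ and $\xi^{(\mathrm m)}$ are independent. Suppose also that, for some $\theta>0$, the law proportional to $\theta^i\,\mathbb P(\xi^{(\mathrm c)}=i)$ satisfies (1), with variance $\sigma_\theta^2$. Condition the population to have $n$ individuals and $k$ alleles. Then its clusters $\mathbb C_1,\dots,\mathbb C_k$ can be coupled with trees $\mathcal T^1,\dots,\mathcal T^k$ so that, uniformly in $k$,*

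$$
\mathbb P\Bigl(\max_{i\le k}d_{\rm GH}(\mathbb C_i,\mathcal T^i)>C\log n+t\Bigr)\le Ce^{-ct}.
$$

*Given the cluster sizes, the $\mathcal T^i$ are independent Brownian trees with masses $|\mathbb C_i|$ and parameter $\sigma_\theta$.*

**Remark.** Proposition 1 in [4] describes the sizes of the macroscopic clusters when $k$ is of order $\sqrt n$. Part (ii) describes, for any $k$, the geometry of all the clusters whose size is much larger than $(\log n)^2$.

*Proof.* (i) By Lemmas 3 and 4 in [4], the allelic tree is a Galton–Watson tree with offspring variable $\xi^{(\mathrm m)}_1+\dots+\xi^{(\mathrm m)}_\zeta$. Here $\zeta$ is the first hitting time of $-1$ by the random walk with steps $\xi_i^{(\mathrm c)}-1$.

This walk has negative drift and its steps have an exponential moment. Hence $\zeta$ and the offspring variable have exponential moments too, and $\mathbb E(\zeta)=1/\mathbb E(\xi^{(\mathrm m)})$. The offspring variable equals $1+\sum_{i\le\zeta}(\xi_i^{(\mathrm c)}+\xi_i^{(\mathrm m)}-1)$. By Wald's identities, it has mean $1$ and variance $\sigma^2\mathbb E(\zeta)$, so Theorem 1 applies.

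(ii) Before conditioning, the clusters are i.i.d. The conditioning involves only their sizes and their numbers of mutant-children. By independence, given these data, the clusters are independent Galton–Watson trees with offspring $\xi^{(\mathrm c)}$, conditioned on their sizes. Exponential tilting does not change these conditional laws. Apply Theorem 1 to each cluster and take a union bound over the $k\le n$ clusters. ∎

## 4. Optimality of the logarithmic rate

This last section shows that the logarithm in Theorem 1 is a feature of the trees themselves. It comes from the classical logarithmic correction in the survival probability of a critical branching process. Set

$$
\mu_3=\mathbb E\bigl(\xi(\xi-1)(\xi-2)\bigr),\qquad \beta=1-\frac{2\mu_3}{3\sigma^4}.
$$

For instance, $\beta=1/3$ for the Poisson law and $\beta=1$ for the binary law $p_0=p_2=1/2$.

**Theorem 2.** *Assume (1) and $\beta\ne0$. For every sequence of couplings of $\mathbb T_n$ and $\mathcal T_n$,*

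$$
\lim_{n\to\infty}\mathbb P\Bigl(d_{\rm GH}(\mathbb T_n,\mathcal T_n)\le\frac{|\beta|}{100}\log n\Bigr)=0 .
$$

**Remark.** When $\beta\neq0$, the Prokhorov and Wasserstein distances in Remark 1 after Theorem 1 are therefore exactly of order $n^{-1/2}\log n$. We do not determine the optimal order when $\beta=0$, a case which includes the geometric law.

*Proof.* For an integer $R\ge2$, let $N(R)$ be the number of vertices of $\mathbb T_n$ whose subtree has height exactly $R$. Define $N^*(R)$ in the same way for $\mathcal T_n$. We first show that, with probability tending to $1$, for all integers $R\in[\frac12n^{1/20},2n^{1/20}]$,

$$
N(R)=\frac{2n}{\sigma^2(R+\beta\log R+O(1))^2},\qquad
N^*(R)=\frac{2n}{\sigma^2(R+O(1))^2}. \tag{15}
$$

An additive error $O(n^{2/3})$ is $o(n/R^3)$, so it can be absorbed in the terms $O(1)$.

*The discrete count.* Let $u_R$ be the probability that $\mathbb T$ has height at least $R$. Expanding the generating function of $\xi$ at $1$ gives

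$$
u_{R+1}=u_R-\frac{\sigma^2}2u_R^2+\frac{\mu_3}6u_R^3+O(u_R^4),
$$

and therefore

$$
\frac1{u_{R+1}}-\frac1{u_R}=\frac{\sigma^2}2+\beta\frac{\sigma^4}4u_R+O(u_R^2).
$$

Summing gives first $u_R=2/(\sigma^2R)+O(R^{-2}\log R)$, and then $2/(\sigma^2u_R)=R+\beta\log R+O(1)$. Hence

$$
u_R-u_{R+1}=\frac2{\sigma^2(R+\beta\log R+O(1))^2}.
$$

Let $(\xi_i)$ be i.i.d. copies of $\xi$, and let $\mathbb T^i$ be the tree whose depth-first sequence of offspring numbers starts with $\xi_i,\xi_{i+1},\dots$. On the event $\{|\mathbb T^1|=n\}$, the trees $\mathbb T^1,\dots,\mathbb T^n$ are the subtrees of $\mathbb T^1$.

A tree with height $R$ and more than $n^{1/8}$ vertices has a generation with more than $n^{1/8}/(R+1)$ members, none of which has a subtree of height greater than $R$. This has probability at most $(R+1)\exp(-cn^{1/8}/R^2)\le C\exp(-n^c)$.

The number of indices $i\le n$ for which $\mathbb T^i$ has height $R$ and at most $n^{1/8}$ vertices depends on at most $2n$ of the $\xi_i$. Changing one of them changes this number by at most $n^{1/8}$. By the bounded differences inequality, the number is within $n^{2/3}$ of its mean, except with probability $C\exp(-n^c)$.

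These bounds survive conditioning on $\{|\mathbb T^1|=n\}$, which has probability of order $n^{-3/2}$. The first estimate in (15) follows.

*The Brownian count.* Put $r=\sigma R/2$. An *$r$-maximum* of a Brownian path is a time at which the path is maximal over some interval, at both ends of which it is lower by at least $r$. Up to an error of $1$, the $r$-maxima inside a positive excursion correspond to the points of its tree whose subtree has height exactly $R$.

Neveu and Pitman [17] showed that the $r$-maxima and $r$-minima alternate and form a renewal process. Its increments are distributed as $r^2$ times the exit time of $[-1,1]$, which has mean $1$ and an exponential moment. So, except with probability $C\exp(-n^c)$, the number of $r$-maxima in $[0,s]$ is $s/(2r^2)+O(n^{2/3})$ for all $s\le n+2$.

With probability at least $cn^{-3/2}$, the excursion straddling time $1$ is positive and has duration in $[n,n+1]$. We condition on this event and rescale the excursion to duration $n$. This multiplies heights by $1+O(1/n)$. As the count is monotone in $R$, the second estimate in (15) follows.

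*Comparison.* For a metric space, let $\Lambda(R)$ be the largest number of points $x_1,\dots,x_k$ such that

$$
d(x_i,x_j)+d(x_i,x_l)-d(x_j,x_l)\ge2R\qquad\text{whenever } j,l\ne i .
$$

In a tree, this means that each point is at distance at least $R$ from the subtree spanned by the others. For $\mathbb T_n$ we have

$$
N(R)\le\Lambda(R)\le N(R-1)+2,
$$

and likewise for $\mathcal T_n$ with $N^*$.

For the first inequality, choose a highest point in each of the $N(R)$ disjoint subtrees of height $R$. For the second, suppose that $k\ge3$. The $x_i$ are then the leaves of the subtree that they span, and their pendant segments have length at least $R$. For all $i$ but at most one, the pendant segment of $x_i$ consists of ancestors of $x_i$. The ancestors at distance $R-1$ from these $x_i$ have disjoint subtrees, each of which contains a point counted by $N(R-1)$.

Suppose now that $d_{\rm GH}(\mathbb T_n,\mathcal T_n)<\delta$, where $\delta=\lceil|\beta|\log n/100\rceil+1$. There is then a correspondence between the two trees which distorts distances by less than $2\delta$. Hence the value of $\Lambda(R+3\delta)$ for either tree is at most the value of $\Lambda(R)$ for the other. With $R=\lfloor n^{1/20}\rfloor$, we get

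$$
N(R+3\delta)\le N^*(R-1)+2,\qquad N^*(R+3\delta)\le N(R-1)+2 .
$$

On the event (15), these two inequalities force $3\delta\ge|\beta|\log R-O(1)$, that is, $\delta\ge|\beta|\log n/60-O(1)$. This is impossible for large $n$. ∎
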